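\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathfrak H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Formation of the Kolmogorov--Zakharov spectrum]{On the formation of the Kolmogorov--Zakharov spectrum in the acoustic 3-wave kinetic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the 3-wave kinetic equation for sound in three dimensions lose energy to infinite wavenumber in finite time. We determine the spectrum that carries this energy. Starting from any non-increasing energy spectrum of finite energy, of arbitrary size and possibly of compact support, we construct a global solution such that $|p|^{9/2}f(t,p)\to C\sqrt{P(t)}$ as $|p|\to\infty$, for almost every $t$. Here $P(t)$ is the rate of energy loss and $C$ is the Kolmogorov constant. The Kolmogorov--Zakharov spectrum is therefore created by the dynamics. The same law holds for every finite-energy solution, forced or not, as long as its spectrum is non-increasing beyond some wavenumber. The proof rests on two new properties of the collision operator: it preserves monotone spectra, and on such spectra it dissipates the Boltzmann entropy relative to the Kolmogorov--Zakharov solution.
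\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weak turbulence theory describes the exchange of energy among weakly interacting waves by means of kinetic equations \cite{ZLF,Naz}. When the nonlinearity is quadratic, the wave density $f(t,p)\ge0$ obeys the 3-wave kinetic equation
\begin{equation}\label{WKE}
\begin{aligned}
\partial_tf&=\iint\big[R_{p,p_1,p_2}-R_{p_1,p,p_2}-R_{p_2,p,p_1}\big]\,dp_1dp_2,\\
R_{p,p_1,p_2}&=|V_{p,p_1,p_2}|^2\,\delta(p-p_1-p_2)\,\delta(\omega-\omega_1-\omega_2)\,(f_1f_2-ff_1-ff_2).
\end{aligned}
\end{equation}
This paper concerns sound waves, for which
\begin{equation}\label{acoustic}
p\in\mathbb R^3,\qquad\omega(p)=|p|,\qquad|V_{p,p_1,p_2}|^2=|p||p_1||p_2|.
\end{equation}

The central prediction of the theory is the Kolmogorov--Zakharov (KZ) spectrum. For \eqref{acoustic} it was found by Zakharov and Sagdeev \cite{ZS}, and reads
\begin{equation}\label{KZ}
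f(p)=C\sqrt P\,|p|^{-9/2},
\end{equation}
where $P$ is the flux of energy toward large wavenumbers. This is a stationary solution of infinite energy. Its physical importance comes from the belief that time-dependent solutions produce it. Falkovich and Shafarenko \cite{FS} predicted, and observed numerically, that in a class of wave systems an arbitrary initial distribution acquires a KZ tail in finite time. Later work \cite{CNP,CN,CK} indicates that the route is indirect. A front first runs to infinity and leaves a steeper spectrum behind it, and the KZ spectrum appears only afterwards. A proof must therefore follow the solution beyond its blow-up time.

Soffer and Tran \cite{ST} established the first half of this picture for \eqref{WKE}--\eqref{acoustic}. They showed that energy reaches $|p|=\infty$ in finite time, and that all of it does so eventually. The shape of the spectrum that transports this energy was left open.

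In this work we prove the second half for all non-increasing energy spectra. \emph{At almost every time the solution is asymptotic to \eqref{KZ}, with the exact constant, and $P=P(t)$ is the rate at which energy is being lost.} The data need not be small, smooth, or close to any power law. We know of no earlier proof that solutions of this equation develop the KZ spectrum.

\section{Related results, description of the main results, and outline of the proof}

\subsection{Comparison with related results and with coagulation models}

\begin{itemize}
\item[\bf(R1)] Previous stability results start with the KZ spectrum already in place. The linear theory is due to Balk and Zakharov \cite{BZ}, and is applied to sound by Costa, Krstulovic and Nazarenko \cite{CKN}. For the 4-wave equation of the cubic Schr\"odinger equation and its quantum analogue, there are local solutions with a KZ singularity \cite{EMV}, forced stationary states near the KZ spectrum \cite{CDG}, and global stability under small perturbations \cite{Wang}.

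\item[\bf(R2)] The loss of energy resembles gelation in Smoluchowski's equation. For the multiplicative kernel, that equation can be solved explicitly past the gelation time \cite{NZ}. For other kernels, moment estimates locate the critical tail in a time-averaged sense \cite{EMP}, and local solutions with this tail exist when the data already have it \cite{EV}. Lemma \ref{lem:flux} below is an estimate in the spirit of \cite{EMP,ST}. Such estimates give neither a pointwise limit nor a constant.

\item[\bf(R3)] The classical entropy $\int\log f\,dp$ singles out the Rayleigh--Jeans equilibrium. The entropy structures of Staffilani and Tran \cite{StT} give relaxation to zero on bounded sets of wavenumbers. We use a relative entropy of the kind familiar from linear Markov evolutions \cite{MMP}. Our reference state carries a flux and has no detailed balance, so the sign of the entropy production is not a consequence of convexity.

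\item[\bf(R4)] In \cite{ST} the escaped energy is kept in the state space, as a Dirac mass at infinity. We remove it from the system, as a dissipation acting at very large wavenumbers would. This is the analogue of the non-interacting regime of \cite{CDG}.
\end{itemize}

\subsection{Description of the main results}

Write $k=|p|$ and call $e=k^3f$ the energy spectrum. We prove the following.
\begin{itemize}
\item[(i)] A non-increasing spectrum can be continued for all time as a non-increasing spectrum.
\item[(ii)] While the tail of a spectrum is non-increasing, the energy is absolutely continuous in time, so that the loss rate $P(t)$ is a function.
\item[(iii)] In the same situation, $k^{3/2}e(t,k)\to C\sqrt{P(t)}$ as $k\to\infty$, for almost every $t$.
\item[(iv)] For the solutions in (i) without forcing, all the initial energy is lost in this way, and the cascade never stops for good.
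\end{itemize}
Statements (ii) and (iii) allow arbitrary behavior at small wavenumbers and arbitrary forcing of bounded support. What we do not prove is listed in Remark \ref{rem:limits}.

\subsection{An outline of the proof}

A non-increasing spectrum is a superposition of steps. In Section \ref{sec:steps} we compute the interaction of two steps in closed form. It decreases in $k$ away from the two jumps, and this gives (i).

For (ii) and (iii) we study $\int e\log u\,dk$, where $u=k^{3/2}e$. The difficulty is that sound waves interact at long range: a wavenumber $k$ feels $kx$ with weight $x^{-3/2}$. In particular, energy jumps directly from $k$ to $kx$. Where the spectrum falls steeply, these jumps increase the entropy by more than the other long-range terms decrease it. We pay for the excess with the entropy produced along the progression $k,2k,3k,\dots$ and its translates, using a corrector that telescopes. The whole argument reduces to one inequality for a single triad, Proposition \ref{prop:triad}.

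The resulting H-theorem, in Section \ref{sec:H}, shows that $u$ is nearly constant in $k$ at high wavenumbers. In Section \ref{sec:limit}, a Riccati equation in time identifies the constant.

\section{Weak formulation and statement of the main results}

\subsection{Weak formulation}

For radial $f$ we put
\[
n=k^2f,\qquad e=kn,\qquad u=k^{3/2}e=k^{9/2}f,\qquad E(t)=\int_0^\infty e(t,k)\,dk .
\]
We allow a source $S(k)\ge0$, integrable and of bounded support, with power $J=\int S\,dk$. After integration over the angles and a rescaling of time by a constant, \eqref{WKE}--\eqref{acoustic} becomes
\begin{equation}\label{eq}
\begin{aligned}
\partial_te&=kQ(n)+S,\\
Q(n)(k)&=\int_0^\infty n(q)\big[k^2n(k+q)+k^2n(k-q)\one_{q<k/2}-G(k,q)n(k)\big]dq,
\end{aligned}
\end{equation}
where $G(k,q)=(k+q)^2+(k-q)|k-q|$. From now on $p$ and $q$ are positive numbers. As in \cite{ST}, for $p\ge q$ we define
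\[
\HH_\psi(p,q)=(p+q)^2\psi(p+q)+(p-q)^2\psi(p-q)-2(p^2+q^2)\psi(p)-4pq\,\psi(q).
\]
This vanishes for $\psi(k)=k$. We call $\psi\in C^2([0,\infty))$ \emph{admissible} if $\psi(0)=0$ and $|\psi|+k|\psi'|+k^2|\psi''|$ is bounded. Taylor's formula for $k^2\psi$ then gives
\begin{equation}\label{adm}
|\HH_\psi(p,q)|\le Cpq .
\end{equation}

\begin{definition}[Weak solution]
A measurable function $e\ge0$ on $[0,\infty)\times(0,\infty)$, with $E$ locally bounded, is a weak solution if, for every admissible $\psi$, the map $t\mapsto\int\psi n\,dk$ is locally absolutely continuous and
\begin{equation}\label{weak}
\frac d{dt}\int\psi n\,dk=\iint_{q<p}\HH_\psi(p,q)\,n(p)n(q)\,dp\,dq+\int\frac{\psi S}k\,dk .
\end{equation}
\end{definition}

\subsection{Main results}

Let
\[
\Pi_*=\frac{16}3\,(\pi+4\log2-1)=26.209\ldots
\]
Up to normalization, $\Pi_*^{-1/2}$ is the Kolmogorov constant of the physics literature; see \cite{CKN}.

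\begin{theorem}[The Kolmogorov--Zakharov law]\label{thm:law}
Let $e$ be a weak solution, $0\le t_0<T$ and $k_0>0$. Suppose that $e(t,\cdot)$ is non-increasing on $[k_0,\infty)$ for every $t\in[t_0,T]$. Then the following hold.
\begin{itemize}
\item[(i)] $E$ is absolutely continuous on $[t_0,T]$. The loss rate $P=J-E'$ is nonnegative, and $P\log(2+P)\in L^1(t_1,T)$ for every $t_1>t_0$.
\item[(ii)] For almost every $t\in(t_0,T)$,
\begin{equation}\label{law}
\lim_{k\to\infty}k^{9/2}f(t,k)=\sqrt{P(t)/\Pi_*}\,.
\end{equation}
The convergence also holds in $L^2(t_1,T)$ for every $t_1>t_0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Formation of the spectrum]\label{thm:form}
Let $e_0\in L^1(0,\infty)$ and $S$ be nonnegative and non-increasing. There is a global weak solution with $e(0,\cdot)=e_0$ that is non-increasing in $k$ at every time. It satisfies \eqref{law} for almost every $t>0$. Moreover:
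\begin{itemize}
\item[(i)] If $S=0$ and $e_0\ne0$, then $\int_0^\infty P\,dt=E(0)$, and $\int_T^\infty P\,dt>0$ for every $T$.
\item[(ii)] In general, $T^{-1}\int_0^TP\,dt\to J$ as $T\to\infty$.
\end{itemize}
\end{theorem}

Thus the step $e_0=\one_{k<1}$ generates the tail \eqref{KZ}, and so does the forcing $S=\one_{k<1}$ applied to $e_0=0$.

\begin{remark}
Resonant triads are collinear when $\omega=|p|$, and in the formulation of \cite[Proposition 6]{ST} different rays do not interact. Both theorems therefore apply ray by ray to non-radial $f$, with a flux that depends on the direction.
\end{remark}

\begin{remark}\label{rem:limits}
We do not prove that data that are not monotone develop a monotone tail, so the prediction of \cite{FS} for arbitrary data remains open for this equation. We do not prove uniqueness. We show that $P>0$ on a set of positive measure in every interval $(T,\infty)$, but not that $P>0$ at almost every time after the blow-up.
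\end{remark}

\section{Properties of the collision operator}

\subsection{The collision integral on monotone tails}

\begin{lemma}\label{lem:strong}
Let $e\ge0$ have integral $E<\infty$ and be non-increasing on $(a,\infty)$, where $a\ge0$. For $K>2a$,
\begin{equation}\label{L1}
\int_K^{2K}|kQ(n)|\,dk\le CEK^2e(K/2).
\end{equation}
If $\psi$ vanishes on $(0,4a]$ and $\sum Ke(K/2)\sup_{[K,2K]}|\psi|<\infty$, the sum being over dyadic $K>2a$, then
\begin{equation}\label{dual}
\int\psi\,Q(n)\,dk=\iint_{q<p}\HH_\psi\,n(p)n(q)\,dp\,dq
\end{equation}
whenever the right-hand side converges absolutely.
\end{lemma}

\begin{proof}
For $q<k/2$, the bracket in \eqref{eq} equals
\[
k^2[n(k+q)+n(k-q)-2n(k)]-2q^2n(k).
\]
By monotonicity, $\int|n(k\pm q)-n(k)|\,dk\le q\,n(K/2)$, where the integral is over $k\in[K,2K]$ with $k>2q$. For $q\ge k/2$ the bracket is $O(kq\,n(k))$. This proves \eqref{L1}.

The same bound holds uniformly for $n_\rho=n\one_{(\rho,1/\rho)}$, and $Q(n_\rho)\to Q(n)$ in $L^1(K,2K)$ as $\rho\to0$. For $n_\rho$, identity \eqref{dual} is Fubini's theorem. We conclude by dominated convergence.
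\end{proof}

\subsection{A class of test functions and the flux}

For $R>0$ let
\[
\omega_R(k)=\frac R{R+k},\qquad\psi_R=k\,\omega_R,\qquad\phi_R=k-\psi_R=\frac{k^2}{R+k}.
\]
The function $\psi_R$ is admissible. We define the flux at scale $R$, and an average of $u$ at that scale, by
\[
\Pi_R=\iint_{q<p}\HH_{\phi_R}\,n(p)n(q)\,dp\,dq,\qquad
U_R=\int_0^\infty u(Rx)\,w(x)\frac{dx}x,\qquad w(x)=\frac{\sqrt x}{\pi(1+x)} .
\]
Note that $w\,dx/x$ is a probability measure and that $\int\phi_Rn\,dk=\pi R^{-1/2}U_R$.

\begin{lemma}\label{lem:flux}
There is a kernel $m$ with $C^{-1}w(x)w(y)\le m(x,y)\le Cw(x)w(y)$ such that
\[
\Pi_R=\iint_{y<x}m(x,y)\,u(Rx)u(Ry)\frac{dx}x\frac{dy}y,\qquad\iint_{y<x}m\,\frac{dx}x\frac{dy}y=\Pi_* .
\]
In particular, $\Pi_R$ is comparable to $U_R^2$.
\end{lemma}

\begin{proof}
By scaling, $m=(xy)^{-3/2}\HH_{\phi_1}(x,y)$. We write $\phi_1=\int_0^\infty2(1+r)^{-3}(k-r)_+\,dr$, a superposition of the test functions of \cite{ST}. A direct computation gives
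\[
\HH_{(k-r)_+}(p,q)=\begin{cases}4pq\min(q,r)+(p-q)^2(r-p+q)_+,&r\le p,\\(p+q)^2(p+q-r)_+,&r>p.\end{cases}
\]
The first term contributes a quantity comparable to $pq\min(p,1)\min(q,1)$, and hence to $\phi_1(p)\phi_1(q)$. If $q\ge p/2$, the second term is smaller than the first. The remaining terms are nonnegative, bounded by $4p^2q$, and supported in $r\ge p/2$, $|r-p|\le q$. They contribute at most $Cp^2q^2(1+p)^{-3}\le C\phi_1(p)\phi_1(q)$. This proves the bounds on $m$.

Since $\int_0^\infty(\phi_R(k)-k\phi_R(1))\,dR/R=k\log k$, the mass of $m$ equals
\begin{align*}
&\int_0^1\tau^{-5/2}\big[(1+\tau)^3\log(1+\tau)+(1-\tau)^3\log(1-\tau)-4\tau^2\log\tau\big]d\tau\\
&\qquad=26+\sum_{j=4,6,\dots}\frac{12}{j(j-1)(j-2)(j-3)(j-\frac32)} .
\end{align*}
Let $\Psi=\Gamma'/\Gamma$ be the digamma function. By partial fractions the series equals
\[
-6\big[\tfrac19\Psi(2)-\Psi(\tfrac32)-\Psi(1)+\tfrac19\Psi(\tfrac12)+\tfrac{16}9\Psi(\tfrac54)\big]=\Pi_*-26 .\qedhere
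\]
\end{proof}

For every weak solution, \eqref{weak} gives
\begin{equation}\label{balance}
\frac d{dt}\int\psi_Rn\,dk=-\Pi_R+\int\omega_RS\,dk .
\end{equation}
Hence $E(t)-Jt$ is non-increasing, and
\begin{equation}\label{apriori}
\int_0^TU_R^2\,dt\le C\big(E(0)+JT\big)\quad\text{for all }R>0 .
\end{equation}
Since $E=\sup_R\int\psi_Rn\,dk$ is also lower semicontinuous, $E$ is right-continuous.

\subsection{The interaction of two steps}\label{sec:steps}

Let $e(k)=\nu((k,\infty))$, where $\nu\ge0$ is a finite measure of bounded support. By bilinearity,
\[
kQ(n)(k)=\frac12\iint\Phi(k;\lambda,\mu)\,\nu(d\lambda)\,\nu(d\mu).
\]
Here $\Phi$ is the limit as $\eps\to0$ of
\[
k^3\int_{\substack{\eps<|q|<\lambda\\ \eps<|k-q|<\mu}}\frac{dq}{|q||k-q|}-\one_{k<\lambda}\int_\eps^\mu G(k,q)\frac{dq}q-\one_{k<\mu}\int_\eps^\lambda G(k,q)\frac{dq}q .
\]
These integrals are elementary. For $\lambda\ge\mu$ they give $\Phi=0$ when $k>\lambda+\mu$, and otherwise
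\[
\Phi=\begin{cases}
k^2\log\big[(1-\frac k\mu)\min(1-\frac k\lambda,\frac\mu{k+\mu})\big]+6k^2-4k(\lambda+\mu),&k<\mu,\\[3pt]
-k^2\log(1-\mu^2/k^2)-\mu^2,&\mu<k<\lambda-\mu,\\[3pt]
k^2\log\dfrac{k^2(\lambda-k)}{\lambda\mu(k-\mu)}-\mu^2,&\max(\mu,\lambda-\mu)<k<\lambda,\\[8pt]
k^2\log\dfrac{\lambda\mu}{(k-\lambda)(k-\mu)},&\lambda<k<\lambda+\mu .
\end{cases}
\]

\begin{proposition}\label{prop:steps}
The function $\Phi$ is non-increasing in $k$ on each of $(0,\mu)$, $(\mu,\lambda)$ and $(\lambda,\infty)$. It tends to $0$ as $k\to0$, and it is nonnegative for $k>\lambda$. It is bounded in $L^2(0,K)$ uniformly in $\lambda,\mu\le K$.
\end{proposition}

\begin{proof}
The formulas match at $k=\lambda-\mu$ and at $k=\lambda+\mu$. For $k,\lambda,\mu\le K$ they give
\[
|\Phi|\le C_K\big(1+|\log|k-\lambda||+|\log|k-\mu||\big).
\]
It remains to check monotonicity in each of the four ranges. We use $2\log z-z\le2\log2-2$.

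\emph{Case 1.} Both factors under the logarithm are decreasing and less than $1$. Therefore $\partial_k\Phi\le12k-8\mu-k^2/(\mu-k)\le(4-2\sqrt8)k<0$.

\emph{Case 2.} Here $\Phi=\sum_{j\ge2}\mu^{2j}k^{2-2j}/j$, which decreases.

\emph{Case 3.} Put $\xi=k/\lambda$. Since $\lambda-k<\mu$,
\begin{align*}
\frac{\partial_k\Phi}k&\le2\log\frac k{k-\mu}-\frac k{k-\mu}+2\log\xi+2-\frac\xi{1-\xi}\\
&\le2\log(2\xi)-\frac\xi{1-\xi}\le3-4(1-\xi)-\frac1{1-\xi}<0 .
\end{align*}

\emph{Case 4.} Here $\partial_k\Phi/k$ is the sum of $2\log z-z-1<0$ over the two values $z=\lambda/(k-\lambda)$ and $z=\mu/(k-\mu)$.
\end{proof}

\subsection{An inequality for a single triad}

We introduce the functions
\begin{align*}
\alpha(x)&=(x+1)^3x^{-5/2},\qquad\beta(x)=x^3(x+1)^{-5/2},\\
\mathfrak b(x)&=\alpha(x-1)\one_{x>2}+\beta(x)-\big(\alpha(x)+\beta(x-1)\big)\one_{x>1}\qquad(x>0),\\
b(x)&=-\mathfrak b(x)-x^{-2}\beta(1/x)\qquad(x>1),\\
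c(x)&=\tfrac54\big(x+\tfrac12\big)^{-1/2}-\tfrac{18}5(x+1)^{-5/2}\qquad(x\ge1).
\end{align*}
We have $\alpha(x)+\beta(x-1)=2x^{1/2}+6x^{-3/2}$ and $|\mathfrak b(x)|\le C(1+x)^{-3/2}$. Moreover,
\begin{equation}\label{meanzero}
\int_0^\infty\mathfrak b\,dx=\lim_{L\to\infty}\int_{L-1}^L(\beta-\alpha)\,dx=0 .
\end{equation}
For $a,a'\ge0$ let
\[
\Lambda(a,a')=a'-a-a\log\frac{a'}a,\qquad\Omega(a,a')=aa'\log\frac{a'}a-\frac{a'^2-a^2}2 .
\]
We set $\Lambda(0,a')=a'$, and $\Lambda(a,0)=\infty$ for $a>0$. The function $\Omega$ is extended by continuity. Then
\[
\Lambda(a,a')\ge\frac{(a-a')^2}{2\max(a,a')},\qquad|\Omega|\le a^2+a'^2,\qquad\Omega\le0\ \text{ if }a'\ge a .
\]
If $a'=(1-\theta)a$ with $0\le\theta\le1$, then
\begin{equation}\label{series}
\Lambda(a,a')=a\sum_{j\ge2}\frac{\theta^j}j,\qquad\Omega(a,a')=a^2\sum_{j\ge3}\frac{\theta^j}{j(j-1)}\le\frac{a^2\theta^3}2 .
\end{equation}
Finally, we put
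\[
W^0_x(a,a')=\tfrac12b(x)(a'-a)^2+4x^{-3/2}\Omega(a,a'),\qquad W_x=W_x^0+c(x)(a-a')_+^2 .
\]

In the next proposition, $a,a_1,a_2$ stand for the values of $u$ on the triad $k,kx,k(x+1)$. The right-hand side is entropy production, $W^0$ is what it has to control, and the terms containing $c$ form the telescoping corrector.

\begin{proposition}[Triad inequality]\label{prop:triad}
Let $x>1$, $X=x+1$ and $r=X/x$. If $a,a_1,a_2\ge0$, $a_1\le x^{3/2}a$ and $a_2\le r^{3/2}a_1$, then
\begin{multline}\label{triad}
x^{-2}W_r(a_1,a_2)+W_X(a,a_2)-c(x)(a-a_1)_+^2+X^{-11/2}(a_2-a)^2\\
\le a\big[\alpha(x)\Lambda(a_1,a_2)+\beta(x)\Lambda(a_2,a_1)\big].
\end{multline}
\end{proposition}

We first collect some inequalities in one variable. Write $\tau=1/x$ and $\sigma=1/X$, so that $r=1+\tau$ and $\sigma\le\frac12$. Set
\begin{gather*}
M=\alpha(x)+\beta(x)=x^{1/2}(r^3+r^{-5/2}),\qquad\gamma=\tfrac{11}4X^{-3/2}+18X^{-7/2},\\
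b_0=7.83-3.35\tau,\qquad\kappa=9-3.4\tau,\qquad A=M-x^{-2}\kappa .
\end{gather*}

\begin{lemma}\label{lem:num}
For $x>1$ the following hold.
\begin{itemize}
\item[(a)] $b(X)\le-\gamma-2X^{-11/2}$, and $c(x)-c(X)\ge2X^{-3/2}-\gamma/2$.
\item[(b)] $0<c(x)<1$, $b(r)\le b_0\le\kappa$, and $b(r)+2c(r)\le\kappa$.
\item[(c)] $M\ge1.4\,x^{-2}\kappa$, $A\ge x^{1/2}(2+\tau/2)$, and
\[
M-x^{-1/2}\kappa\ge x^{1/2}(2-8.5\tau+9.06\tau^2)>0 .
\]
\item[(d)] $X^{3/2}\big(c(x)+X^{-3/2}\big)^2\le A$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have
\[
-X^{-1/2}b(X)\ge(1-\sigma)^{-5/2}+(1+\sigma)^{-5/2}-2-6\sigma^2=\tfrac{11}4\sigma^2+\tfrac{1155}{64}\sigma^4+\tfrac{15015}{512}\sigma^6+\cdots,
\]
and all the coefficients are positive. Also,
\[
c(x)-c(X)=\tfrac58\int_{X-1/2}^{X+1/2}z^{-3/2}dz-9\int_X^{X+1}z^{-7/2}dz\ge\tfrac58X^{-3/2}-9X^{-7/2}.
\]

(b) First, $X^{1/2}c(x)\ge\frac54-\frac9{10}>0$. On $[1,2]$ the function $c$ increases, because there $(r+1)^{7/2}\le9(\frac43)^{3/2}(r+\frac12)^{3/2}<14.4\,(r+\frac12)^{3/2}$. Thus $c(r)\le c(2)<0.56$. For $x\ge2$ we have $c(x)<0.8$.

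Next, $b(r)\le2r^{1/2}+6r^{-3/2}-\beta(r)$. By convexity on $[1,2]$, we have $2r^{1/2}+6r^{-3/2}\le8-3.05\tau$. The derivative $\beta'(r)=\frac12r^2(r+6)(r+1)^{-7/2}$ exceeds $0.3$ at $r=1$ and at $r=2$. It has no interior minimum, since $\beta''$ has the sign of $24-12r-r^2$. Hence $\beta(r)\ge0.17+0.3\tau$. This gives $b(r)\le b_0$, and $b_0+1.12\le\kappa$.

(c) The function
\[
g(\tau)=\tau^{-2}\big(r^{-5/2}-1+\tfrac52\tau\big)=\tfrac{35}4\int_0^1(1-\xi)(1+\tau\xi)^{-9/2}d\xi
\]
is convex, with $g(1)=\frac32+2^{-5/2}>\frac53$ and $g'(1)=-1.07\ldots<-1$. Therefore $\tau+g(\tau)\ge\frac83$ on $(0,1]$, and
\[
r^3+r^{-5/2}=2+\tfrac\tau2+\tau^2\big(3+\tau+g(\tau)\big)\ge2+\tfrac\tau2+\tfrac{17}3\tau^2 .
\]
On the other hand, $\tau^{1/2}\kappa\le6\sqrt{15/17}<\frac{17}3$, so $x^{-2}\kappa\le\frac{17}3x^{1/2}\tau^2$. The three inequalities follow. The last quadratic is positive because $8.5^2<8\cdot9.06$.

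(d) Put $\rho=\sqrt{1-\sigma}$. By (c),
\[
X^{-1/2}A\ge\frac{3\rho}2+\frac1{2\rho}=2-\frac\sigma2+\frac{(1-\rho)^3}{2\rho}\ge2-\frac\sigma2 .
\]
On $[0,\frac12]$ we have $(1-\sigma/2)^{-1/2}\le1+\sigma/4+0.12\sigma^2$; since the Taylor coefficients are positive, it suffices to check this at $\sigma=\frac12$. Hence
\[
X^{1/2}c(x)+\sigma\le1.25+1.3125\sigma-3.45\sigma^2\le1.414-0.183\sigma\le\sqrt{2-\sigma/2}.
\]
The second inequality holds because $1.4955^2<4\cdot3.45\cdot0.164$. The third holds at both endpoints, and hence throughout by concavity. Squaring gives (d).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:triad}]
If $a=0$, all three values vanish. By homogeneity we may take $a=1$. Write
\[
z=a_1,\quad z'=a_2,\quad y=(1-z)_+,\quad y'=(1-z')_+,\quad\Delta=|z-z'| .
\]
We must show that $N+F\le0$, where
\begin{align*}
N&=x^{-2}W_r(z,z')-\alpha\Lambda(z,z')-\beta\Lambda(z',z),\\
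F&=W_X(1,z')+X^{-11/2}(z'-1)^2-c(x)y^2 .
\end{align*}
By Lemma \ref{lem:num}(a) and \eqref{series},
\begin{equation}\label{F}
F\le\begin{cases}-\frac12\gamma(z'-1)^2,&z'\ge1,\\c(x)(y'^2-y^2)-2X^{-3/2}y'^2z',&z'\le1.\end{cases}
\end{equation}

\emph{Case 1: $z'\ge z$.} Then $F\le0$, and we may assume $z'>0$. By Lemma \ref{lem:num}(b,c),
\[
N\le\tfrac12\Delta^2\big(x^{-2}b_0-M/z'\big)\le\tfrac12x^{-2}b_0\Delta^2(1-1.4/z').
\]
This settles the case $z'\le1.4$. For $z'>1.4$, we use $\Delta\le(1-r^{-3/2})z'$ and $z'(z'-1.4)\le\frac54(z'-1)^2$. We also have $x^{-2}b_0=r^2b_0\sigma^2\le18\sigma^2$ and
\[
(1-r^{-3/2})^2\le\tfrac94\sigma^2(1-\sigma/4)^2\le1.22\,\sigma^{3/2}.
\]
Consequently $N\le14\sigma^{7/2}(z'-1)^2$. Since $\gamma\ge29\sigma^{7/2}$, \eqref{F} gives $N+F\le0$.

In the remaining cases $z'<z$, and we may assume $z'>0$. Let $\theta=\Delta/z$ and $\Sigma=\sum_{j\ge3}\theta^j/j\ge\theta^3/3$. We have $z\le x^{3/2}$, $\alpha=x^{1/2}r^3$ and $r^{9/2}\ge8\tau$. Therefore \eqref{series} gives
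\[
4x^{-2}r^{-3/2}\Omega(z,z')\le2x^{-1/2}r^{-3/2}z\Sigma\le\tfrac14\alpha z\Sigma .
\]
Since $\Lambda(z,z')=\Delta^2/(2z)+z\Sigma$, we obtain
\begin{equation}\label{N}
N\le-\frac{\Delta^2}{2z}\Big[M-zx^{-2}\kappa+\frac{\alpha\theta}2\Big].
\end{equation}

\emph{Case 2: $1\le z'<z$.} Both $N$ and $F$ are nonpositive, by \eqref{F}, \eqref{N} and Lemma \ref{lem:num}(c).

\emph{Case 3: $z'<1<z$.} Here $\theta\ge y'$ and $\theta\ge1-1/z$. So $N\le-\frac12\theta^2h(z)$, where
\[
h(z)=zM-z^2x^{-2}\kappa+\tfrac\alpha2(z-1).
\]
This function is concave, and $h(1)=A\ge2$. Since $\alpha\ge x^{1/2}(1+3\tau)>\frac{10}3$, Lemma \ref{lem:num}(c) gives
\[
h(x^{3/2})\ge2x^2-8.5x+9+2.5(x-1)=2(x-\tfrac32)^2+2 .
\]
Hence $N\le-y'^2$, whereas $F\le c(x)y'^2\le y'^2$.

\emph{Case 4: $z'<z\le1$.} Here $N\le-A\Delta^2/(2z)$. Moreover $y'^2-y^2\le2y'\Delta$ and $y'^2z'\ge y'^2z-y'\Delta$. Thus
\[
F\le2\big(c(x)+X^{-3/2}\big)y'\Delta-2X^{-3/2}zy'^2\le X^{3/2}\big(c(x)+X^{-3/2}\big)^2\frac{\Delta^2}{2z},
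\]
and Lemma \ref{lem:num}(d) completes the proof.
\end{proof}

\section{Existence of monotone solutions and formation of the spectrum}

\subsection{Existence of monotone solutions}

\begin{proposition}\label{prop:exist}
Under the hypotheses of Theorem \ref{thm:form}, there is a global weak solution with datum $e_0$ that is non-increasing in $k$ at every time.
\end{proposition}

\begin{proof}
\textbf{Step 1: A regularized equation.} Fix $K\ge1$. Write $\min(e_0,K)\one_{k<K}=\nu_0((k,K])$ and $S_K=\min(S,K)\one_{k<K}=\nu_S((k,K])$, with finite measures $\nu_0,\nu_S\ge0$ on $(0,K]$. For $\lambda,\mu\le K$ let
\[
\Phi_L=\one_{k<K}\max\big(-L,\min(\Phi,L)\big).
\]
By Proposition \ref{prop:steps} we can choose $L$ so that $\|\Phi-\Phi_L\|_{L^1(0,K)}\le K^{-3}$ for all such $\lambda,\mu$. By the same proposition, $\Phi_L$ increases only through jumps at $\lambda$ and $\mu$, of size at most $2L$. Since $\Phi_L(0^+)=0$,
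\[
-\partial_k\Phi_L=\mathfrak g_{\lambda,\mu}-2L(\delta_\lambda+\delta_\mu),
\]
where $\mathfrak g_{\lambda,\mu}$ is a nonnegative measure on $(0,K]$ of mass $4L$.

Let $\mathfrak m(t)=\|\nu_0\|+t\|\nu_S\|$, and consider
\[
\partial_t\nu=\frac12\iint\mathfrak g_{\lambda,\mu}\,\nu(d\lambda)\nu(d\mu)-2L\,\mathfrak m(t)\,\nu+\nu_S,\qquad\nu(0)=\nu_0 .
\]
Picard iteration in total variation, with an integrating factor, gives a nonnegative solution. Its mass solves $y'=2Ly(y-\mathfrak m)+\mathfrak m'$ and therefore equals $\mathfrak m$. In particular, the solution is global. The function $e_K=\nu((k,K])$ is bounded, is non-increasing, and satisfies
\[
\partial_te_K=\one_{k<K}\,kQ(n_K)+S_K+\varrho_K,\qquad\|\varrho_K(t)\|_{L^1}\le(1+t)^2/K .
\]

\textbf{Step 2: The limit $K\to\infty$.} We apply \eqref{dual} to $\psi=\psi_R\one_{k<K}$. For $q<p<K$ we have $\HH_\psi\le\HH_{\psi_R}$. Hence \eqref{balance} holds for $e_K$ as an inequality, with an error $(1+t)^2/K$. On each interval $[0,T]$ we deduce that the energy is bounded, that \eqref{apriori} holds up to this error, and that
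\begin{align*}
\int_0^Re_K\,dk&\le2\int\omega_R(e_0+TS)\,dk+\frac{C_T}K,\\
\int_0^T\!\!\int_R^\infty e_K\,dk\,dt&\le2\pi R^{-1/2}\int_0^TU_R\,dt\le\frac{C_T}{\sqrt R}.
\end{align*}
For admissible $\psi$ of bounded support and large $K$, the function $e_K$ satisfies \eqref{weak} up to an error that tends to zero. By \eqref{adm}, the maps $t\mapsto\int\psi n_K\,dk$ are equicontinuous.

Helly's theorem now gives a subsequence that converges almost everywhere in $k$, for every $t$, to a non-increasing function $e(t,\cdot)$. By the two displayed bounds, the convergence holds in $L^1([0,T]\times(0,\infty))$. Using \eqref{adm}, we pass to the limit in \eqref{weak}. A general admissible $\psi$ is obtained by multiplying it by a smooth cutoff at a scale tending to infinity, again using \eqref{adm}.
\end{proof}

\subsection{The H-theorem}\label{sec:H}

In this subsection and the next two, $e$ satisfies the hypotheses of Theorem \ref{thm:law}. The equation and that theorem are invariant under $e\mapsto\lambda^2e(t,\lambda k)$, with the source rescaled accordingly. We may thus assume that $k_0=\frac12$ and that $S=0$ on $[1,\infty)$.

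Monotonicity gives $u(k)\le CU_k$ for $k\ge1$. Hence, for $k\ge1$ and $x\ge1$,
\begin{equation}\label{basic}
u(t,kx)\le x^{3/2}u(t,k),\qquad u(t,k)\le C\sqrt k,\qquad\int_{t_0}^Tu(t,k)^2\,dt\le C .
\end{equation}
Since $e(t,\cdot)$ is integrable, we also have $u(t,k)=o(\sqrt k)$ for each $t$. Let $\bar u=u\one_{k\ge1}$.

\begin{proposition}[H-theorem]\label{prop:H}
For every $t_1\in(t_0,T)$,
\begin{gather}
\int_{t_1}^T\!\!\int_8^\infty\!\!\int_2^\infty\big(u(t,kx)-u(t,k)\big)^2\frac{dx}{x^{11/2}}\frac{dk}k\,dt<\infty,\label{diss}\\
\sup_{k\ge1}\int_{t_1}^Tu(t,k)^2\log\big(2+u(t,k)\big)\,dt<\infty .\label{LlogL}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{basic}, $\int e(t,k)\log(2+k)\,dk$ is finite for almost every $t$. Decreasing $t_1$, we may assume that it is finite at $t=t_1$.

Fix a smooth non-decreasing function $\zeta$ that equals $0$ on $(0,4]$ and $1$ on $[8,\infty)$. For $R\ge16$ and $0<\delta\le1$ put
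\[
\omega=\omega_R,\qquad\chi=\zeta\omega,\qquad\ell=\log(u+\delta).
\]
A subscript $x$ on $u,\bar u,\ell,\chi,\zeta$ or $\omega$ now denotes evaluation at $kx$. We write
\[
\langle F\rangle=\int_{t_1}^T\!\!\int_0^\infty F\,\frac{dk}k\,dt .
\]
Constants and $O(\cdot)$ terms are independent of $R$ and $\delta$ unless indicated. We shall change weights repeatedly by means of
\begin{equation}\label{weights}
|\langle g(k)\,\bar u_x\bar u_{x'}\rangle|\le C\int|g|\frac{dk}k,\qquad\int|\chi_x-\chi_1|\frac{dk}k\le C|\log x| .
\end{equation}
The first bound follows from \eqref{basic}. The second holds for $\zeta$ and $\omega$ as well.

\textbf{Step 1: The entropy balance.} Let
\[
\mathcal H(t)=\int\chi\,k^{-3/2}\Big(\int_0^u\log(v+\delta)\,dv\Big)dk .
\]
The inner integral lies between $-1$ and $u\log(2+u)$. Hence $\mathcal H(T)-\mathcal H(t_1)\ge-C$.

By Lemma \ref{lem:strong}, the equation $\partial_te=kQ(n)$ holds almost everywhere in $k>4$. By \eqref{L1} and \eqref{basic}, $\chi\ell\,\partial_te$ is integrable in $(t,k)$. We apply the chain rule, and then \eqref{dual} with $\psi=k\chi\ell$. In the variables $q=k$ and $p=kx$ this gives
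\begin{equation}\label{I123}
-C\le\mathcal H(T)-\mathcal H(t_1)=I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&=\int_1^\infty\Big\langle u_1u_x\big[\alpha(x)\chi_{x+1}(\ell_{x+1}-\ell_x)+\beta(x-1)\chi_{x-1}(\ell_{x-1}-\ell_x)\big]\Big\rangle dx,\\
I_2&=4\int_1^\infty x^{-3/2}\big\langle\chi_1u_1u_x(\ell_x-\ell_1)\big\rangle dx,\\
I_3&=\int_{t_1}^T\!\!\iint_{q<p}\ell(p)\,\HH_{k\chi}(p,q)\,n(p)n(q)\,dp\,dq\,dt .
\end{align*}
All the integrands vanish unless $p\ge2$.

We check absolute convergence. For $I_2$, use $|u_1u_x(\ell_x-\ell_1)|\le u_1^2+u_x^2$. For $I_3$, use the bounds of Step 2 and $|\ell(p)|\le C_\delta\log(2+p)$. In $I_1$ we have
\[
u_x|\ell_{x\pm1}-\ell_x|\le C_\delta\log(2+p)\,|u_{x\pm1}-u_x| ,
\]
so it suffices to bound $I_1$ with this substitution. The range $1<x<2$ is covered by \eqref{weights}, because there $k\ge1$ and $\beta(x-1)\chi_{x-1}\le C\omega_1$. In the range $x>2$, that is $q<p/2$, monotonicity gives $\int|u(p\pm q)-u(p)|\,dp\le Cq\,u(K/2)$ on each block $K\le p\le2K$. This block contributes at most
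\[
C_\delta\,K^{1/2}\omega(K)\log(2+K)\int_{t_1}^TE(t)\,u(t,K/2)\,dt,
\]
which is summable over dyadic $K\ge2$.

\textbf{Step 2: The flux term $I_3$.} We have $\HH_{k\chi}=-\HH_{\phi_R}-\HH_{(1-\zeta)\psi_R}$. The function $(1-\zeta)\psi_R$ is admissible uniformly in $R$. By \eqref{adm}, \eqref{basic} and $u|\ell|\le1+u^2$, its contribution is $O(1)$.

For the other part we use Lemma \ref{lem:flux} and $u\ell\ge u\log_+u-1$. The term $-1$ contributes at most $C\int U_R\,dt=O(1)$. On the region $R/2<q<p<R$ we have $u(p),u(q)\ge u(R)/3$. Therefore
\begin{equation}\label{I3}
I_3\le C-C^{-1}\int_{t_1}^Tu(t,R)^2\log_+\big(u(t,R)/3\big)\,dt .
\end{equation}

\textbf{Step 3: The terms $I_1$ and $I_2$.} As $\delta\to0$, the quantity $u_x(\ell_{x'}-\ell_x)$ tends to $u_{x'}-u_x-\Lambda(u_x,u_{x'})$. It is bounded above by $|u_{x'}-u_x|$, which is integrable by Step 1. We apply Fatou's lemma and shift the variable $x$ by one. The boundary terms at $x=\infty$ vanish because $u=o(\sqrt k)$. Discarding part of the nonnegative $\Lambda$ terms, we find
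\[
\limsup_{\delta\to0}I_1\le\int_0^\infty\langle\mathfrak b_\chi u_1u_x\rangle\,dx-\mathcal F,
\]
where
\begin{align*}
\mathfrak b_\chi&=\chi_x\big[\alpha(x-1)\one_{x>2}+\beta(x)\big]-\big[\alpha(x)\chi_{x+1}+\beta(x-1)\chi_{x-1}\big]\one_{x>1},\\
\mathcal F&=\int_1^\infty\Big\langle u_1\big[\alpha(x)\chi_{x+1}\Lambda(u_x,u_{x+1})+\beta(x)\chi_x\Lambda(u_{x+1},u_x)\big]\Big\rangle dx .
\end{align*}

For $x>2$,
\[
\mathfrak b_\chi-\chi_x\mathfrak b=-x^{1/2}(\chi_{x+1}+\chi_{x-1}-2\chi_x)+O(x^{-1/2})\sum_\pm|\chi_{x\pm1}-\chi_x| .
\]
The function $k|\chi'|+k^2|\chi''|$ is bounded in $L^\infty$ and in $L^1(dk/k)$, uniformly in $R$. Using also \eqref{weights}, we obtain for all $x>0$
\[
|\mathfrak b_\chi|\le\frac C{(1+x)^{3/2}},\qquad\int|\mathfrak b_\chi-\chi_1\mathfrak b|\frac{dk}k\le\frac{C(1+|\log x|)}{(1+x)^{3/2}} .
\]
By the first bound, the region $k<1$ contributes at most
\[
C\int_{t_1}^T\Big(\int_0^1k^2n\,dk\Big)\Big(\int_3^\infty p^{-3/2}u\,dp\Big)dt=O(1).
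\]
We may therefore replace $u$ by $\bar u$. By the second bound and \eqref{weights}, we may then replace $\mathfrak b_\chi$ by $\chi_1\mathfrak b$, at a cost $O(1)$.

Rescaling $k$ and using \eqref{weights} once more, we have
\begin{align*}
\langle\chi_1\bar u_x^2\rangle&=\langle\chi_1\bar u_1^2\rangle+O(|\log x|),\\
\langle\chi_1(\bar u_x-\bar u_1)^2\rangle&=\langle\chi_1(\bar u_{1/x}-\bar u_1)^2\rangle+O(|\log x|).
\end{align*}
Write $2\bar u_1\bar u_x=\bar u_1^2+\bar u_x^2-(\bar u_x-\bar u_1)^2$. The squares contribute $O(1)$ by \eqref{meanzero}. Folding $(0,1)$ onto $(1,\infty)$ gives
\[
\int_0^\infty\langle\mathfrak b_\chi u_1u_x\rangle\,dx=\frac12\int_1^\infty b(x)\big\langle\chi_1(u_x-u_1)^2\big\rangle dx+O(1).
\]
In the same way, $I_2$ converges to $4\int_1^\infty x^{-3/2}\langle\chi_1\Omega(u_1,u_x)\rangle\,dx+O(1)$. Altogether,
\begin{equation}\label{I12}
\limsup_{\delta\to0}\,(I_1+I_2)\le\int_1^\infty\big\langle\chi_1W_x^0(u_1,u_x)\big\rangle dx-\mathcal F+O(1).
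\end{equation}

\textbf{Step 4: Use of the triad inequality.} By \eqref{basic}, Proposition \ref{prop:triad} applies to $(u_1,u_x,u_{x+1})$ when $k\ge1$. We multiply \eqref{triad} by $\zeta_1\omega_{x+1}\le\min(\chi_x,\chi_{x+1})$ and integrate in $t$, $k$ and $x$. The right-hand side is at most $\mathcal F$. Each term on the left converges absolutely. For the terms containing $c$, this follows from $\int_0^\infty x^{-1/2}\omega_x\,dx=\pi(R/k)^{1/2}$.

In the first term of \eqref{triad} we replace $k$ by $k/x$, and we take $r=1+1/x\in(1,2)$ as the variable, with $|dr|=x^{-2}dx$. The weight becomes $\zeta_{r-1}\omega_r$. By \eqref{weights} it may be changed to $\zeta_1\omega_r$ at a cost $O(1)$, since $|\log(r-1)|$ is integrable. In the second term we take $X\in(2,\infty)$ as the variable. These two ranges together cover $(1,\infty)$, and we obtain
\begin{align*}
\mathcal F\ge{}&\int_1^\infty\big\langle\zeta_1\omega_xW^0_x(u_1,u_x)\big\rangle dx+\int_1^\infty c(x)\big\langle\zeta_1(\omega_x-\omega_{x+1})(u_1-u_x)_+^2\big\rangle dx\\
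&+\mathcal D_R-O(1),
\end{align*}
where $\mathcal D_R=\int_2^\infty x^{-11/2}\langle\zeta_1\omega_x(u_x-u_1)^2\rangle\,dx$.

The second integral is nonnegative. In the first, $|W_x^0|\le Cx^{-3/2}(u_1^2+u_x^2)$, so $\zeta_1\omega_x$ may be changed to $\chi_1$ at a cost $O(1)$. Combining this with \eqref{I123}, \eqref{I3} and \eqref{I12}, we arrive at
\[
\mathcal D_R+\int_{t_1}^Tu(t,R)^2\log_+\big(u(t,R)/3\big)\,dt\le C\qquad\text{for all }R\ge16 .
\]
Together with \eqref{basic}, this proves \eqref{LlogL}. Letting $R\to\infty$ gives \eqref{diss}.
\end{proof}

\subsection{Absolute continuity of the energy}\label{sec:ac}

Wavenumbers below $1$ contribute little to $U_R$. Indeed,
\begin{equation}\label{low}
\int(u-\bar u)(Rx)\,w(x)\frac{dx}x\le CR^{-1/2}\int_0^1k^2n\,dk\le CR^{-1/2}.
\end{equation}
By \eqref{LlogL} and Jensen's inequality, $U_R^2\log(2+U_R)$ is bounded in $L^1(t_1,T)$ for $R\ge1$. By Lemma \ref{lem:flux}, so is $\Pi_R\log(2+\Pi_R)$. The family $\Pi_R$ is therefore weakly relatively compact in $L^1(t_1,T)$.

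By \eqref{balance},
\[
\int_{t'}^{t''}\Pi_R\,dt\longrightarrow E(t')-E(t'')+J(t''-t')\qquad\text{as }R\to\infty .
\]
Hence $E$ is absolutely continuous on $[t_1,T]$, and $\Pi_R$ converges weakly to $P=J-E'\ge0$. By convexity, $P\log(2+P)\in L^1(t_1,T)$. Since $E(t)-Jt$ is monotone and right-continuous at $t_0$, absolute continuity extends to $[t_0,T]$.

Subtracting \eqref{balance} from $E'=J-P$, we find
\begin{equation}\label{ODE}
\pi R^{-1/2}\,\partial_tU_R=\Pi_R-P+O(1/R).
\end{equation}

\subsection{Convergence to the Kolmogorov--Zakharov spectrum}\label{sec:limit}

We measure the oscillation of $u$ at scale $R$ by
\[
V_R(t)=\int|u(t,Rx)-U_R(t)|\,w(x)\frac{dx}x .
\]
By Lemma \ref{lem:flux},
\begin{equation}\label{osc}
|\Pi_R-\Pi_*U_R^2|\le CU_RV_R .
\end{equation}

\begin{lemma}\label{lem:osc}
There are functions $G_j\in L^1(t_1,T)$, $j\ge1$, that decrease to $0$ almost everywhere and satisfy $V_R^2\le G_j$ for all $R\ge j$.
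\end{lemma}

\begin{proof}
Let $D(t,k)=\int_2^8(\bar u(kx)-\bar u(k))^2\,dx/x$. By \eqref{diss} and \eqref{basic}, $\langle D\rangle<\infty$.

If $1\le\mu\le2$, we compare both $\bar u(k)$ and $\bar u(k\mu)$ with $\bar u(kx)$ for $4<x<8$. This gives
\[
(\bar u(k\mu)-\bar u(k))^2\le C\big(D(k)+D(k\mu)\big).
\]
For $\lambda\ge1$, take $i_0=\lfloor\log_2\lambda\rfloor+1$ and $\mu=\lambda^{1/i_0}$. By the Cauchy--Schwarz inequality,
\[
(\bar u(k\lambda)-\bar u(k))^2\le Ci_0\sum_{i=0}^{i_0}D(k\mu^i).
\]
For $y\le z\le\lambda y$ we have $w(y)w(\lambda y)\le\lambda^{-1/4}\min(z,1/z)^{1/4}$. We integrate first in $y$ and then in $\lambda$, and obtain
\[
\iint\big(\bar u(Rx)-\bar u(Ry)\big)^2w(x)w(y)\frac{dx}x\frac{dy}y\le C\int\min(z,1/z)^{1/4}D(Rz)\frac{dz}z .
\]
In view of \eqref{low}, we may take $G_j=C/j+C\int\min(k/j,1)^{1/4}D(t,k)\,dk/k$.
\end{proof}

\begin{proposition}\label{prop:limit}
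For almost every $t\in(t_1,T)$, we have $u(t,k)\to\sqrt{P(t)/\Pi_*}$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Let $t_*$ be a Lebesgue point of $P$ and of every $G_j$, with $G_j(t_*)\to0$. Almost every point has these properties. Put
\[
\lambda=\sqrt{P(t_*)/\Pi_*},\qquad Y_R(s)=U_R\big(t_*+\pi\Pi_*^{-1}R^{-1/2}s\big).
\]
By \eqref{ODE}, \eqref{osc} and Lemma \ref{lem:osc}, for each $\eps>0$ and $s_0>0$ we have
\[
|Y_R'-Y_R^2+\lambda^2|\le\eps Y_R^2+g_R\quad\text{on }[0,s_0],\qquad\int_0^{s_0}g_R\,ds\to0\quad\text{as }R\to\infty .
\]

Suppose that $Y_R(0)\ge\lambda+2\eta$ along a sequence $R\to\infty$, for some $\eta>0$. Choose $\eps$ and $c_1>0$ such that $(1-\eps)y^2-\lambda^2\ge c_1y^2$ for $y\ge\lambda+\eta$. For large $R$ in the sequence, $Y_R$ stays above $\lambda+\eta$ on $[0,s_0]$, and
\[
(-1/Y_R)'\ge c_1-g_R/\eta^2 .
\]
Integrating gives $1/\eta\ge c_1s_0-o(1)$, which is false for large $s_0$.

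Suppose instead that $Y_R(0)\le\lambda-2\eta$ along a sequence. Choose $\eps$ and $c_1>0$ such that $(1+\eps)y^2-\lambda^2\le-c_1$ for $0\le y\le\lambda-\eta$. For large $R$ in the sequence, $Y_R$ stays below $\lambda-\eta$, and $Y_R'\le-c_1+g_R$. Then $Y_R(s_0)<0$ if $s_0$ is large, which is again impossible.

Hence $U_R(t_*)\to\lambda$. Since also $V_R(t_*)\to0$, the functions $x\mapsto u(t_*,Rx)$ converge to $\lambda$ in $L^1(\frac12,2)$. As $x^{-3/2}u(t_*,Rx)$ is non-increasing on this interval, the convergence holds at $x=1$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:law} and \ref{thm:form}}

Part (i) of Theorem \ref{thm:law} was proved in Section \ref{sec:ac}. The limit \eqref{law} is Proposition \ref{prop:limit}. Convergence in $L^2(t_1,T)$ follows from \eqref{LlogL} and Vitali's theorem.

For Theorem \ref{thm:form}, we take the solution of Proposition \ref{prop:exist} and apply Theorem \ref{thm:law} on every interval $[0,T]$. By \eqref{balance},
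\begin{equation}\label{Ebound}
E(t)\le\int\omega_R(e_0+tS)\,dk+\pi R^{-1/2}U_R(t).
\end{equation}

Let $S=0$. Then $E$ is non-increasing, and $U_R\in L^2(0,\infty)$ by \eqref{apriori}. Hence $\lim_{t\to\infty}E(t)\le\int\omega_Re_0\,dk$, which tends to $0$ with $R$. This gives $\int_0^\infty P\,dt=E(0)$. On the other hand, $\Pi_R\le CR\,E(0)^2$, so that
\[
\frac{E(T)}R\ge\int\frac{e_0}{R+k}\,dk-CT\,E(0)^2 .
\]
The integral diverges as $R\to0$, because $e_0$ is non-increasing and nonzero. Therefore $\int_T^\infty P\,dt=E(T)>0$, and (i) is proved.

For general $S$ and large $T$, \eqref{apriori} provides a time $t\in[T-\sqrt T,T]$ with $U_R(t)^2\le C\sqrt T$. Since $E(T)\le E(t)+J\sqrt T$, \eqref{Ebound} gives
\[
\limsup_{T\to\infty}\frac{E(T)}T\le\int\omega_RS\,dk .
\]
Letting $R\to0$ proves (ii). \qed

\end{document}
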